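\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SA}{SA}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

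\title{Uniform Kazhdan Constants and Expanders Modulo Almost Every Integer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for most integers $n$, the spectral gap of \emph{every} symmetric probability measure on $\SL(d,\Z/n\Z)$, or on its affine extension, is comparable to the least mass that the measure puts outside a proper subgroup. In particular, Margulis' graphs are expanders uniformly over all generating sets of bounded size, for a set of moduli of density arbitrarily close to one. For almost all $n$, the least Kazhdan constant of a generating set of $\SL(d,\Z/n\Z)$ has order $(\log\log n)^{-1/2}$. In contrast, $(\SL(2,\Z)\ltimes\Z^2,\Z^2)$ is not a uniform Kazhdan pair.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Uniform Property $(T)$}

For a finite subset $S$ of a group $\Gamma$ and a unitary representation $\pi$, put
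\[
\kappa_\Gamma(S,\pi)=\inf_{\|v\|=1}\ \max_{s\in S}\|\pi(s)v-v\|.
\]
Let $\kappa_\Gamma(S)$ be the infimum over all $\pi$ without invariant vectors, and let $\kappa(\Gamma)$ be the infimum of $\kappa_\Gamma(S)$ over all finite generating sets. Lubotzky \cite{Lub} asked when $\kappa(\Gamma)>0$. Negative answers were given by Gelander and \.Zuk \cite{GZ} and by Osin \cite{Osin}. Recent work of Lubotzky and Yao \cite{LY}, Yao \cite{Yao}, and Gelander, Lubotzky and Yao \cite{GLY} shows that $\kappa(\Gamma)=0$ for every infinite finitely generated linear group, even if the size of $S$ is bounded.

Write $\SA(d,R)=\SL(d,R)\ltimes R^d$. Pham \cite{Pham} proved that the action of $\SA(2,\Z)$ on the plane is uniformly non-amenable, as a step towards the following question.

\begin{problem}[\cite{Pham}]\label{pb1}
Is $\kappa_{\SA(2,\Z)}(S,\pi)$ bounded away from zero as $S$ runs over all generating sets and $\pi$ over all representations without $\Z^2$-invariant vectors?
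\end{problem}

\subsection{Uniform Property $(\tau)$ and Expanders}

The motivation for Problem \ref{pb1} was to show that Margulis' graphs \cite{Mar}, the Schreier graphs of $\SA(2,\Z)$ on $(\Z/n\Z)^2$, expand at a rate which does not depend on the generators. This is an instance of the independence problem of Lubotzky and Weiss \cite{LW}, which we state for congruence quotients; compare \cite[Problem 2]{Pham}.

\begin{problem}\label{pb2}
For which sets of moduli $n$ are the groups $\SL(d,\Z/n\Z)$ and $\SA(d,\Z/n\Z)$ expanders, uniformly over all generating sets?
\end{problem}

For a fixed generating set of a Zariski dense subgroup of $\SL(d,\Z)$, expansion is known for all moduli \cite{BoG,BV}, with a constant that depends on the set. Uniform results have been confined to finite fields. Breuillard and Gamburd \cite{BrG} proved uniform expansion of $\SL(2,\F_p)$ for almost all primes $p$. Lindenstrauss and Varj\'u \cite{LV} transferred expansion from $\SL(d,\F_p)$ to $\SA(d,\F_p)$. Becker and Breuillard \cite{BB2} recently treated all finite simple groups of Lie type of bounded rank, and perfect groups, again for almost all primes.

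These moduli have density zero, and a typical modulus cannot be treated one prime at a time. A generating set may be chosen freely modulo each prime, and a typical integer has divisors made of many primes of comparable size. Expansion of each factor gives no evident bound for the product that is independent of the number of factors.

\subsection{Main Results}

Let $\mu$ be a symmetric probability measure on a non-trivial finite group $\Gamma$. Let $\gap(\mu,\pi)$ be the least eigenvalue of $1-\pi(\mu)$, and let $\gap(\mu)$ be its minimum over the non-trivial irreducible $\pi$. The obvious obstruction to a spectral gap is measured by
\[
\beta(\mu)=\min\{\mu(\Gamma\setminus H)\,:\,H\text{ a proper subgroup of }\Gamma\}.
\]
One always has $\gap(\mu)\le2\beta(\mu)$. We show that it is usually the only obstruction.

Fix a simply connected almost simple Chevalley group scheme $\G\le\SL_d$ over $\Z$, such as $\SL_d$ itself, and put $G_n=\G(\Z/n\Z)$. An irreducible representation of $G_n$ has \emph{level} $n$ if it does not factor through $G_m$ for a proper divisor $m$ of $n$. All constants may depend on $\G$ and $d$.

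\begin{theorem}[Main Theorem]\label{main}
There exist $\epsilon,c,p_0>0$ and a set $\cX\subset\N$ with $|\cX\cap[1,X]|\ll X^{1-c}$ such that the following holds. If $n\notin\cX$, then for every symmetric probability measure $\mu$ on $G_n$ and every irreducible representation $\pi$ of level $n$,
\[
\gap(\mu,\pi)\ \ge\ \epsilon\min_{p\mid n,\ p\ge p_0}\beta(\mu\bmod p)\ \ge\ \epsilon\,\beta(\mu).
\]
\end{theorem}

Neither $\epsilon$ nor $\cX$ depends on $\mu$, on the size of its support, or on the number of prime factors of $n$. To reach the affine group we extend the theorem of Lindenstrauss and Varj\'u to all moduli, which was one of the intended applications of Problem \ref{pb1}. Let $\theta$ denote the linear part.

\begin{theorem}\label{affine}
There is an absolute constant $c_0>0$ such that for all $d,n\ge2$ and every symmetric probability measure $\mu$ on $\SA(d,\Z/n\Z)$,
\[
\gap(\mu)\ge c_0\min\{\gap(\theta_*\mu),\beta(\mu)\}.
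\]
\end{theorem}

\begin{corollary}[Uniform expansion]\label{cor1}
Let $\Gamma_n$ be $G_n$ or $\SA(d,\Z/n\Z)$. There is $c'>0$ such that for all $t\in(0,1)$, all but $O(t^{c'}X)$ integers $2\le n\le X$ satisfy
\[
t\,\beta(\mu)\le\gap(\mu)\le2\beta(\mu)
\]
for every symmetric probability measure $\mu$ on $\Gamma_n$. For these $n$, every generating set $S$ has $\kappa_{\Gamma_n}(S)\ge\sqrt{2t/|S|}$.
\end{corollary}

Thus Margulis' graphs are uniform expanders, for all generating sets of a given size, along a set of moduli of lower density arbitrarily close to one. The dependence on $|S|$ cannot be removed, and we can determine the worst case.

\begin{corollary}[Uniform Kazhdan constants]\label{cor2}
For all $n$ outside a set of density zero, $\kappa(G_n)\asymp(\log\log n)^{-1/2}$.
\end{corollary}

It is conjectured that every finite set generating a dense subgroup of a compact simple Lie group has a spectral gap. The analogous statement holds, with a uniform constant, in certain infinite profinite groups.

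\begin{corollary}[Compact groups]\label{cor3}
There exist $\epsilon',c''>0$ and a set $\cP$ of primes, with at least $X^{c''}$ elements below $X$ for all large $X$, such that the following holds. If $S$ is a finite set generating a dense subgroup of $K=\prod_{p\in\cP}\G(\F_p)$, then
$\kappa_K(S,L^2_0(K))\ge\epsilon'|S|^{-1/2}$.
\end{corollary}

For a very lacunary set $\cP$ this could be deduced from \cite{BrG,BB2}. Finally, these applications cannot be reached through Problem \ref{pb1}.

\begin{proposition}\label{negative}
Problem \ref{pb1} has a negative answer, already for generating sets with three elements.
\end{proposition}

We do not solve Problem \ref{pb2} completely, since we cannot show that $\cX$ is finite. Our method says nothing about powers of a fixed prime, or about moduli whose prime factors are all below a small power of $\log n$. For prime moduli it does not improve on \cite{BB2}.

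\subsection{Outline of the Article}

Section \ref{sec:prelim} collects the tools and deduces the corollaries. In Section \ref{sec:bad} we count the square-free moduli for which some random walk concentrates on a subgroup. The idea of counting through the arithmetic Nullstellensatz comes from \cite{BrG,BB2}. Here we show that the whole modulus divides a single integer attached to boundedly many random words, and we count the divisors of that integer. In Section \ref{sec:main} we run the method of Bourgain and Gamburd \cite{BoG}, in the form due to Varj\'u \cite{Var}, for tuples which generate modulo most primes. We then pass to arbitrary measures by sampling. Section \ref{sec:affine} proves Theorem \ref{affine} and Proposition \ref{negative}.

\section{Notations and Preliminaries}\label{sec:prelim}

The letters $p$ and $\omega(n)$ denote a prime and the number of prime divisors of $n$. We use $|G_n|\le n^{d^2}$. The constant $p_0$ is taken large enough for the statements of this section. We also require that for $p\ge p_0$ the group $G_p$ is quasisimple and its non-trivial irreducible representations have dimension at least $p^{2/3}$; see \cite{LS}.

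\subsection{Dirichlet Forms}

For a vector $v$ in a unitary representation, put
\[
\cE_\mu(v)=\la v-\pi(\mu)v,v\ra=\tfrac12\sum_g\mu(g)\|\pi(g)v-v\|^2.
\]
The distance from $v$ to the invariant vectors is at most $(\cE_\mu(v)/\gap(\mu))^{1/2}$. If $\mu$ is supported on $S\cup S^{-1}$, then $\kappa_\Gamma(S)^2\ge2\gap(\mu)$. If $S$ generates $\Gamma$, then the measure $\frac1{2|S|}\sum_{s\in S}(\delta_s+\delta_{s^{-1}})$, which we call the \emph{symmetric measure on $S$}, has $\beta\ge1/|S|$. The quantity $\beta$ does not decrease on passing to a non-trivial quotient.

\begin{lemma}\label{trivial}
We have $|\Gamma|^{-3}\beta(\mu)\le\gap(\mu)\le2\beta(\mu)$.
\end{lemma}

\begin{proof}
For the upper bound, test on the vector $\delta_H\in\ell^2(\Gamma/H)$. For the lower bound, let $\beta=\beta(\mu)>0$. The elements of mass at least $\beta/|\Gamma|$ generate $\Gamma$, and each of them satisfies $\|sv-v\|^2\le2|\Gamma|\cE_\mu(v)/\beta$. Hence $\|gv-v\|^2\le2|\Gamma|^3\cE_\mu(v)/\beta$ for all $g$. If $v$ is a unit vector in a non-trivial irreducible representation, the left side has mean $2$.
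\end{proof}

\subsection{Anti-concentration and the Nullstellensatz}

The next theorem is the source of all uniformity in this paper.

\begin{theorem}[{\cite[Theorem 1.3]{BB1}}]\label{anti}
There is $c_\G>0$ with the following property. Let $\mu$ be a finitely supported probability measure on $\G(\C)$ giving mass at most $1-b$ to every coset of a proper algebraic subgroup. Then every proper closed subvariety $Y$ satisfies $\mu^{*\ell}(Y)\ll\deg(Y)\,e^{-c_\G b\ell}$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1]{KPS}}]\label{null}
Let $P_1,\dots,P_s\in\Z[x_1,\dots,x_r]$ have degree at most $D$, coefficients at most $e^h$ in absolute value, and no common complex zero. Then the ideal that they generate over $\Z$ contains an integer $R\ge1$ with $\log R\ll_{r,s}D^r(h+D)$.
\end{theorem}

\subsection{Flattening}

Call $q>1$ \emph{admissible} if it is square-free and its prime factors are at least $p_0$. The following product theorem rests on \cite{Hel,BGT,PS}.

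\begin{theorem}[{\cite[Proposition 14]{Var}, \cite[\S4]{SGV}}]\label{product}
For every $\epsilon_0>0$ there is $\delta_0>0$ with the following property. Let $q$ be admissible and let $A\subset G_q$ be symmetric, with $|A|<|G_q|^{1-\epsilon_0}$. If
\[
|A\cap gH|<[G_q:H]^{-\epsilon_0}|G_q|^{\delta_0}|A|
\]
for every coset $gH$ of a proper subgroup, then $|A^3|\gg_{\epsilon_0}|A|^{1+\delta_0}$.
\end{theorem}

\begin{lemma}\label{flat}
For every $\epsilon_0>0$ there are $\delta>0$ and $j\in\N$ such that the following holds for large admissible $q$. If $\nu$ is a symmetric probability measure on $\Gamma=G_q$ with
\begin{equation}\label{eq:nonconc}
\nu(gH)\le[\Gamma:H]^{-\epsilon_0}|\Gamma|^{\delta}
\end{equation}
for every coset of a proper subgroup, then $\|\nu^{*j}\|_2^2\le|\Gamma|^{-1+2\epsilon_0}$.
\end{lemma}

\begin{proof}
We may assume $\delta_0\le\epsilon_0$. Put $\delta=\delta_0/2$ and $K=|\Gamma|^{\delta'}$, with $\delta'>0$ small. Condition \eqref{eq:nonconc} passes to convolution powers. So it suffices to show that $\|\nu*\nu\|_2\le\|\nu\|_2/K$ whenever $\|\nu\|_2^2>|\Gamma|^{-1+2\epsilon_0}$.

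Suppose not. The Balog--Szemer\'edi--Gowers lemma \cite[Lemma 15]{Var} gives a symmetric set $A$ such that, for an absolute constant $C$,
\[
K^{-C}\ll|A|\,\|\nu\|_2^2\ll K^C,\qquad|A^3|\ll K^C|A|,\qquad\min_A\,\nu*\nu\gg K^{-C}/|A|.
\]
For small $\delta'$, the hypotheses of Theorem \ref{product} hold, so $|A|^{\delta_0}\ll K^C$. But \eqref{eq:nonconc} with $H=\{1\}$ gives $|A|\gg K^{-C}|\Gamma|^{\epsilon_0/2}$, a contradiction.
\end{proof}

\subsection{A Polynomial Test for Generation}

\begin{lemma}\label{test}
There is an integer polynomial $f(x,y)$ in the entries of two matrices such that:
\begin{enumerate}
\item if $x,y\in\G(\C)$ and $f(x,y)\ne0$, then $\la x,y\ra$ is Zariski dense;
\item if $p\ge p_0$, $x,y\in G_p$ and $f(x,y)\ne0$, then $\la x,y\ra=G_p$;
\item $f$ does not vanish identically on $G_p\times G_p$ for $p\ge p_0$, nor on $\G(\C)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
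Let $\mathfrak g$ be the Lie algebra of $\G$. Let $N$ be the factorial of Jordan's constant for $d\times d$ matrices. Choose $x_0,y_0\in\G(\C)$ whose $N$-th powers generate a Zariski dense subgroup. By Burnside's theorem there are words $w_i$ such that the $\Ad w_i(x_0^N,y_0^N)$ form a basis of $\End(\mathfrak g)$. Let $f(x,y)$ be the determinant of the family $\Ad w_i(x^N,y^N)$ in an integral basis, with inverses written as adjugates. Since $\G(\Z)$ is Zariski dense, $f$ is non-zero at an integer point, which gives (3).

Suppose that $H=\la x,y\ra$ is not dense, respectively not $G_p$. If $H$ is finite, of order prime to $p$ in case (2), then $x^N$ and $y^N$ commute by Jordan's theorem. Otherwise $H$ preserves a proper non-zero subspace of $\mathfrak g$. In case (1) this is the Lie algebra of its closure. In case (2) it is the span of the logarithms of its elements of order $p$, which is proper by Nori's theorem \cite[Theorems A and B]{Nori}. In all cases the $\Ad w_i(x^N,y^N)$ lie in a proper subalgebra, so $f(x,y)=0$.
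\end{proof}

Let $\rho(x)=\bigoplus_{i=0}^{\deg f}x^{\otimes i}$ and $\Delta=(\dim\rho)^2$. Then $f(x,y)$ is a bilinear function of $\rho(x)$ and $\rho(y)$. The next lemma is a linear form of escape from subvarieties \cite{EMO}.

\begin{lemma}\label{escape}
Let $p\ge p_0$.
\begin{enumerate}
\item If $S$ generates $G_p$, then some subset of $S$ of size at most $\Delta$ generates $G_p$. Moreover $f(x,y)\ne0$ for some products $x,y$ of at most $\Delta$ elements of $S$.
\item Let $\nu$ give mass at most $3/5$ to each proper subgroup of $G_p$. Then $k$ independent samples from $\nu$ fail to generate with probability at most $\PP(\mathrm{Bin}(k,2/5)<\Delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $H\le G_p$, let $A(H)$ be the algebra spanned by $\rho(H)$ over $\F_p$, and let $H^*=\{g\in G_p:\rho(g)\in A(H)\}$. This is a subgroup. If $H$ is proper, then $f$ vanishes on $H\times H$, hence on $H^*\times H^*$ by bilinearity, so $H^*$ is proper. Adjoining to $H$ an element outside $H^*$ increases $\dim A(H)$, which is at most $\Delta$. This proves (2) and the first claim of (1).

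The span of the images of products of at most $r$ elements of $S$ increases strictly with $r$ until it equals $A(G_p)$. The second claim of (1) follows by bilinearity.
\end{proof}

\subsection{Proofs of Corollaries \ref{cor1}, \ref{cor2} and \ref{cor3}}

By partial summation, the number of $n\le X$ with a divisor in $\cX$ larger than $B$ is at most
\begin{equation}\label{eq:multiples}
X\sum_{m\in\cX,\ m>B}m^{-1}\ll XB^{-c}.
\end{equation}

\subsubsection{} Suppose that $n$ has no such divisor. Every non-trivial irreducible representation of $G_n$ has some level $m\mid n$, and either $m\notin\cX$ or $m\le B$. Theorem \ref{main} and Lemma \ref{trivial} give $\gap(\mu)\ge\min\{\epsilon,B^{-3d^2}\}\beta(\mu)$. By Theorem \ref{affine}, the same holds for $\SA(d,\Z/n\Z)$ up to the factor $c_0$. Corollary \ref{cor1} follows from \eqref{eq:multiples} for small $t$, and it is trivial for other $t$.

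\subsubsection{} We first show that $\kappa(G_n)\le2\,\omega(n)^{-1/2}$ for every $n\ge2$; compare \cite{LY}. Let $S$ be the union of the $\omega(n)$ direct factors $G_{p^a}$ of $G_n$. For each factor choose a unit vector $v_p$ in a non-trivial irreducible representation of it. Each element of $S$ moves at most one summand of $\omega(n)^{-1/2}\bigoplus_pv_p$, which proves the bound.

Conversely, let $S$ generate $G_n$, and suppose that $n$ has no divisor in $\cX$ larger than $B$. By Lemma \ref{escape}, a subset $S_1\subset S$ of size at most $\Delta\omega(n)$ generates $G_p$ for all $p\mid n$ with $p\ge p_0$. A subset $S_2\subset S$ of size at most $B^{d^2+1}$ generates $G_m$ for all $m\mid n$ with $m\le B$. Take both non-empty, and let $\mu$ be the average of the symmetric measures on $S_1$ and $S_2$. Theorem \ref{main} and Lemma \ref{trivial} give
\[
\kappa_{G_n}(S)^2\ge2\gap(\mu)\gg\min\{\omega(n)^{-1},B^{-5d^2}\}.
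\]
For $n\le X$ take $B^{5d^2}=\log\log X$. Corollary \ref{cor2} follows from \eqref{eq:multiples} and the Hardy--Ramanujan theorem that $\omega(n)\sim\log\log n$ for almost all $n$.

\subsubsection{} Put each prime $p>y$ in $\cP$ independently, with probability $p^{c/2-1}$. The expected number of $m\in\cX\setminus\{1\}$ which are products of distinct primes of $\cP$ is at most $\sum_{m\in\cX,\,m>y}m^{c/2-1}$. This is less than $1/2$ for large $y$. Almost surely $|\cP\cap[1,X]|\ge X^{c/3}$ for large $X$. So we may fix $\cP$ with this density and with no such $m$. Theorem \ref{main} then applies to every non-trivial irreducible representation of $K$, and to the symmetric measure on $S$. This proves Corollary \ref{cor3}.

\section{Counting Bad Moduli}\label{sec:bad}

Fix $k\ge2$; in this section constants may also depend on $k$. On the free group with basis $a_1,\dots,a_k$, consider the measure
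\[
\lambda=\tfrac12\delta_1+\tfrac1{4k}\sum_i(\delta_{a_i}+\delta_{a_i^{-1}}).
\]
For a $k$-tuple $S$ in a group, let $\mu_S$ be the image of $\lambda$ under $w\mapsto w(S)$. Let $\cW$ be the finite set of pairs of positive words of length at most $\Delta$. For $(u,v)\in\cW$ put $\Phi_{u,v}(S)=f(u(S),v(S))$.

A \emph{random equation of length $\ell$} is the polynomial
\[
P(S)=f(w(S),w'(S)),
\]
where $w,w'$ are independent with law $\lambda^{*\ell}$. It has degree $O(\ell)$ in the entries of $S$, and integer coefficients of size $e^{O(\ell)}$.

\begin{definition}
Let $\alpha>0$. An admissible $q$ is \emph{$\alpha$-bad} if there are $(u,v)\in\cW$ and $S\in G_q^k$ such that $\Phi_{u,v}(S)$ is invertible modulo $q$ and a random equation of length $\ell=2\lceil\log q\rceil$ satisfies
\[
\PP\big(P(S)\equiv0\bmod q\big)\ge e^{-\alpha\ell}.
\]
\end{definition}

\begin{proposition}\label{count}
There are $\alpha,c_2>0$ such that the number of $\alpha$-bad $q\le X$ is $O(X^{1-c_2})$.
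\end{proposition}

Fix $(u,v)\in\cW$. Write $\Phi=\Phi_{u,v}$ and $U=\{S\in\G(\C)^k:\Phi(S)\ne0\}$, and put $m=k\dim\G+1$.

\begin{lemma}\label{nozero}
There is $c_1>0$ such that $m$ independent random equations of length $\ell$ have a common zero in $U$ with probability $O(\ell^me^{-c_1\ell})$.
\end{lemma}

\begin{proof}
Let $S\in U$. By Lemma \ref{test}, $S$ generates a Zariski dense subgroup. So $\mu_S$ gives mass at most $1-1/(2k)$ to each coset of a proper algebraic subgroup. Fix $y_1\in\G(\C)$ such that $f(\cdot,y_1)$ is not identically zero on $\G(\C)$. If $P(S)=0$, then either $f(w(S),y_1)=0$, or $w'(S)$ lies in the proper subvariety $\{f(w(S),\cdot)=0\}$. These subvarieties have bounded degree. Theorem \ref{anti} gives
\[
\PP(P(S)=0)\ll e^{-c_1\ell},\qquad\text{uniformly in }S\in U.
\]

Now reveal $P_1,\dots,P_m$ one at a time. By B\'ezout's inequality, the common zero set of $P_1,\dots,P_i$ in $U$ has $O(\ell^i)$ irreducible components. Choose a point in each. Outside an event of probability $O(\ell^ie^{-c_1\ell})$, the equation $P_{i+1}$ vanishes at none of these points, and then the dimension drops. After $m$ steps the zero set is empty.
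\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
Let $\ell$ be a large even integer and put $Y=e^{\ell/2}$. Let $\mathcal B$ be the set of $q$ with $2\lceil\log q\rceil=\ell$ which are $\alpha$-bad by virtue of the pair $(u,v)$. These $q$ are at most $Y$.

Let $\Omega$ be the event that $P_1,\dots,P_m$ have no common zero in $U$. On $\Omega$, apply Theorem \ref{null} to the $P_i$, the equations of $\G^k$, and the polynomial $z\Phi-1$ in one more variable $z$. We get an integer $R\ge1$ in the ideal that they generate, which depends only on $P_1,\dots,P_m$. It has at most $\ell^C$ prime factors, for some constant $C\ge1$.

Let $q\in\mathcal B$, with corresponding tuple $S$. With probability at least $e^{-m\alpha\ell}$, all the $P_i(S)$ vanish modulo $q$. If $\Omega$ also holds, then evaluating at $(S,\Phi(S)^{-1})$ shows that $q\mid R$. Take $\alpha\le c_1/(2m)$. By Lemma \ref{nozero},
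\begin{equation}\label{eq:divides}
\PP(\Omega\text{ holds and }q\mid R)\ge\tfrac12e^{-m\alpha\ell}\qquad\text{for every }q\in\mathcal B.
\end{equation}

On the other hand, $R$ has few square-free divisors below $Y$. Put $s=1-1/(2C)$. By Rankin's trick, their number is at most
\[
Y^s\prod_{p\mid R}(1+p^{-s})\le Y^s\exp\Big(\sum_{i\le\ell^C}i^{-s}\Big)\le Y^se^{2C\sqrt\ell}\ll Y^{1-1/(3C)}.
\]
Summing \eqref{eq:divides} over $q$ gives $|\mathcal B|\ll Y^{2m\alpha+1-1/(3C)}$. If also $\alpha\le1/(12Cm)$, this is $O(Y^{1-1/(6C)})$. It remains to sum over $\ell$ and over $\cW$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\subsection{The Exceptional Set}

We choose the constants in the following order.
\begin{itemize}
\item Put $\eta=1/(16d^2)$, and choose $k$ with $\PP(\mathrm{Bin}(k,2/5)<\Delta)\le\eta/2$.
\item Let $J=|\cW|$, and let $\alpha,c_2$ be given by Proposition \ref{count}.
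\item Put $\epsilon_0=\min\{\eta,\alpha/(4d^4J)\}$, and let $\delta,j$ be given by Lemma \ref{flat}.
\item Put $\sigma=\delta/(4d^4J)$.
\end{itemize}
Let $n^*$ be the product of the primes $p\ge p_0$ which divide $n$ exactly once. Define $\cX$ to be the set of $n$ such that $n$ is below a large constant, or $n^*<n^{1-\eta}$, or $n$ has an $\alpha$-bad divisor $q\ge n^\sigma$.

Consider $n\in(X/2,X]$. The second condition forces $n$ to have a powerful divisor $\gg X^\eta$. There are $O(\sqrt Y)$ powerful numbers up to $Y$, so this happens for $O(X^{1-\eta/2})$ integers. By Proposition \ref{count} and partial summation, the third condition holds for $O(X^{1-\sigma c_2})$ integers. Hence $|\cX\cap[1,X]|\ll X^{1-c}$ for some $c>0$.

\subsection{Tuples Which Generate Modulo Most Primes}

We use the following observation from \cite[\S2]{Var}.

\begin{lemma}\label{index}
Let $q$ be admissible and $H\le G_q$. Let $q_H$ be the product of the primes $p\mid q$ for which $H\bmod p$ is a proper subgroup of $G_p$. Then $[G_q:H]\le q_H^{2d^4}$.
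\end{lemma}

\begin{proof}
Suppose that $H$ maps onto $G_p$ but does not contain this factor. Then $H\cap G_p$ is central. So the simple quotient of $G_p$ is a composition factor of the projection of $H$ to $G_{q/p}$, hence of $H\bmod p'$ for some $p'\ne p$. For $p_0$ large, the simple quotients of the groups $G_{p'}$ are pairwise non-isomorphic, so $p'\mid q_H$. Therefore $p$ divides $|G_{q_H}|\le q_H^{d^2}$. It follows that $H$ contains all factors $G_p$ except for a set of primes whose product is at most $q_H^{1+d^2}$.
\end{proof}

\begin{proposition}\label{tuple}
There is $\epsilon>0$ with the following property. Let $n\notin\cX$, and let $q\mid n^*$ with $q\ge n^{1-2\eta}$. Suppose that $S\in G_n^k$ generates $G_p$ for every $p\mid q$. Then $\gap(\mu_S,\pi)\ge\epsilon$ for every irreducible $\pi$ of level $n$.
\end{proposition}

\begin{proof}
Put $\Gamma=G_q$ and $t=\lceil\log n\rceil$. We claim that the image of $\mu_S^{*t}$ in $\Gamma$ satisfies \eqref{eq:nonconc}. This is trivial if $[\Gamma:H]\le|\Gamma|^\delta$. Otherwise $[\Gamma:H]\ge n^{\delta/2}$.

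By Lemma \ref{escape}, for each $p\mid q_H$ some $\Phi_{u,v}(S)$ is non-zero modulo $p$. By pigeonhole, a single $\Phi_{u,v}(S)$ is invertible modulo a divisor $q'$ of $q_H$ with
\[
q'\ge q_H^{1/J}\ge[\Gamma:H]^{1/(2d^4J)}\ge n^\sigma.
\]
Since $n\notin\cX$, the modulus $q'$ is not $\alpha$-bad. Put $\ell=2\lceil\log q'\rceil$. By Lemma \ref{test}, $f$ vanishes modulo $q'$ on $H\times H$. Working in $\Gamma$, we get
\[
\mu_S^{*\ell}(H)^2\le\PP\big(P(S)\equiv0\bmod q'\big)<e^{-\alpha\ell}\le(q')^{-2\alpha}.
\]
By symmetry, $\mu_S^{*\ell}(H)$ is the sum of $\mu_S^{*\ell/2}(gH)^2$ over all cosets. The largest mass of a coset does not increase with time, and $t\ge\ell/2$. Hence
\[
\mu_S^{*t}(gH)\le(q')^{-\alpha/2}\le[\Gamma:H]^{-\epsilon_0},
\]
which proves the claim.

By Lemma \ref{flat}, the image of $\mu_S^{*jt}$ in $\Gamma$ has squared $\ell^2$-norm at most $|\Gamma|^{-1+2\eta}$. The same bound then holds on $G_n$. We conclude by the multiplicity argument of Sarnak and Xue \cite{SX}. The representation $\pi$ is a tensor product over the prime power factors of $n$, and its factor at each $p\mid n^*$ is non-trivial. So $\dim\pi\ge(n^*)^{2/3}\ge n^{1/2}$. Taking the trace of $\mu_S^{*2jt}$ in the regular representation of $G_n$ gives
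\[
n^{1/2}\,\|\pi(\mu_S)\|^{2jt}\le|G_n|\,|\Gamma|^{-1+2\eta}=|G_{n/q}|\,|\Gamma|^{2\eta}\le n^{4\eta d^2}=n^{1/4}.
\]
Since $t\le2\log n$, we obtain $\|\pi(\mu_S)\|\le e^{-1/(16j)}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $n\notin\cX$, and let $b$ be the minimum of $\beta(\mu\bmod p)$ over the primes $p\mid n$ with $p\ge p_0$. We may assume $b>0$. Consider the continuous-time walk
\[
\nu_T=e^{-T}\sum_{i\ge0}\frac{T^i}{i!}\mu^{*i},
\]
and put $\nu=\nu_{1/b}$. The inequality $1-e^{-x}\le x$ gives $\cE_\nu\le b^{-1}\cE_\mu$.

Let $p\mid n^*$, and let $H$ be a proper subgroup of $G_p$. The induced walk on $G_p/H$ has a symmetric kernel, and it leaves the base point at some rate $b_H\ge b$. Let $a(T)=\nu_T(H)$ be its return probability. Every other point has probability at most $1-a(T)$, so $a'\le b_H(1-2a)$. Therefore
\[
\nu(H)\le\tfrac12(1+e^{-2})<\tfrac35.
\]

Let $S=(s_1,\dots,s_k)$ consist of independent samples from $\nu$. Let $q$ be the product of the primes $p\mid n^*$ modulo which $S$ generates. By Lemma \ref{escape} and the choice of $k$,
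\[
\E\log(n^*/q)\le\tfrac\eta2\log n.
\]
By Markov's inequality, $q\ge n^{1-2\eta}$ with probability at least $1/2$. Proposition \ref{tuple} applies on this event. So every unit vector $v$ of an irreducible representation of level $n$ satisfies
\[
\tfrac12\epsilon\le\E\,\cE_{\mu_S}(v)=\tfrac12\cE_\nu(v)\le\tfrac12b^{-1}\cE_\mu(v).
\]
This proves Theorem \ref{main}.\qed

\section{Uniform Kazhdan Constants for the Affine Group}\label{sec:affine}

\subsection{A Linearity Test}

The use of a fourth moment below is inspired by \cite{LV}. We combine it with the linearity test of Blum, Luby and Rubinfeld \cite{BLR}. In this subsection and the next, $o(1)$ denotes a quantity which tends to zero with a parameter $\delta$, uniformly in all other data.

Let $W=(\Z/m\Z)^d$ with $d\ge2$, and let $O\subset W$ be the set of vectors of order $m$. Put
\[
Q=\{(\xi_1,\xi_2,\xi_3,\xi_4)\in O^4:\xi_1+\xi_2=\xi_3+\xi_4\}.
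\]

\begin{lemma}\label{blr}
Let $\phi:O\to\C$ satisfy $|\phi|\le1$ and
\[
\re\,\E_Q\,\phi(\xi_1)\phi(\xi_2)\overline{\phi(\xi_3)\phi(\xi_4)}\ge1-o(1).
\]
Then $|\E_O\,\phi\overline\chi|\ge1-o(1)$ for some character $\chi$ of $W$.
\end{lemma}

\begin{proof}
For any $a,b\in W$, the set of $\xi$ with $\xi,\xi+a,\xi+a+b\in O$ has density at least $\prod_p(1-3p^{-2})>0$ in $W$. So conditioning on such events changes the mean of a non-negative function by at most a bounded factor.

Let $F(a)$ be the mean of $\phi(\xi+a)\overline{\phi(\xi)}$ over the $\xi$ with $\xi,\xi+a\in O$. The average in the hypothesis is a weighted mean of $|F(a)|^2$, with weights comparable to the uniform ones. Hence $\E_a(1-|F(a)|^2)=o(1)$. Since $|\phi|\le1$, it follows that $|\phi|=1-o(1)$ and $\phi(\xi+a)\overline{\phi(\xi)}=F(a)+o(1)$, both in mean square.

Apply this to the three pairs among $\xi$, $\xi+a$, $\xi+a+b$. We get $F(a+b)=F(a)F(b)+o(1)$ in mean square over $(a,b)\in W^2$. Therefore
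\[
\re\sum_\chi|\hat F(\chi)|^2\hat F(\chi)=\re\,\E_{a,b}\,F(a)F(b)\overline{F(a+b)}\ge1-o(1).
\]
By Parseval's identity, some $\chi$ has $\re\hat F(\chi)\ge1-o(1)$. Finally, $|\E_O\,\phi\overline\chi|^2$ is a weighted mean of $F(a)\overline{\chi(a)}$, again with weights comparable to the uniform ones.
\end{proof}

\subsection{Proof of Theorem \ref{affine}}

Put $\Gamma=\SA(d,\Z/n\Z)$ and $V=(\Z/n\Z)^d$. Write $\gamma=\gap(\theta_*\mu)$ and $\beta=\beta(\mu)$, and assume that both are positive. We need only consider an irreducible representation $\cH$ on which $V$ acts non-trivially.

The characters of $V$ occurring in $\cH$ form one orbit $O$. It consists of all characters of order $m$, for some $m\mid n$ with $m>1$, and it generates a group $W\cong(\Z/m\Z)^d$. Write $\cH=\bigoplus_{\xi\in O}\cH_\xi$, and rescale the norm so that $\|v\|^2=\E_O\|v_\xi\|^2$. Suppose that a unit vector $v$ has $\cE_\mu(v)\le\delta\min\{\gamma,\beta\}$. We derive a contradiction for small $\delta$.

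The function $\xi\mapsto\|v_\xi\|$ lies in a representation of the linear part, and its Dirichlet form is at most $\delta\gamma$. So it equals $1+o(1)$ in mean square. Put
\[
u_\xi=v_\xi/\max\{\|v_\xi\|,\tfrac12\}.
\]
This operation is equivariant and $2$-Lipschitz. Hence $\cE_\mu(u)\le4\cE_\mu(v)$, all $\|u_\xi\|\le1$, and $\|u\|=1-o(1)$.

Consider the vector
\[
\Psi=\big(u_{\xi_1}\otimes u_{\xi_2}\otimes\overline{u_{\xi_3}}\otimes\overline{u_{\xi_4}}\big)_{(\xi_1,\xi_2,\xi_3,\xi_4)\in Q},
\]
with its squared norm defined by averaging over $Q$. The group $V$ acts trivially on the space containing $\Psi$. Each coordinate of a uniform element of $Q$ is uniform in $O$, by transitivity. So $\|\Psi\|=1-o(1)$ and $\cE_\mu(\Psi)\le16\,\cE_\mu(u)\le64\delta\gamma$. Thus $\Psi$ is within $o(1)$ of an invariant vector, and
\[
\re\la g\Psi,\Psi\ra\ge1-o(1)\qquad\text{for \emph{every} }g\in\Gamma.
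\]
This is the hypothesis of Lemma \ref{blr} for $\phi(\xi)=\la(gu)_\xi,u_\xi\ra$. Every character of $W$ is evaluation at an element of $V$. So for each $g$ there is $t\in V$ with $|\la tgu,u\ra|\ge1-o(1)$.

Put $D(g)=\min_{|z|=1}\|gu-zu\|$. This function is symmetric and subadditive. We have shown that every coset of $V$ contains an element with $D\le\delta_1$, where $\delta_1=o(1)$.

For $t\in V$ we have $\la tu,u\ra=\E_O\,\xi(t)+o(1)$. The mean on the right is a product over the prime powers $p^a$ dividing $m$ exactly. The factor at $p^a$ is $1$ if $p^a\mid t$, and otherwise it is $0$ or $-1/(p^d-1)$. So either $t\in mV$ and $D(t)=0$, or $|\la tu,u\ra|\le\frac13+o(1)$ and $D(t)\ge1$.

It follows that every $g\in\Gamma$ has $D(g)\le\delta_1$ or $D(g)\ge1-\delta_1$. Once $\delta_1<1/3$, the set $H=\{D\le\delta_1\}$ is therefore a subgroup. It is proper, because $mV\ne V$. Hence
\[
4\delta\beta\ge\cE_\mu(u)\ge\tfrac12\,\mu(\Gamma\setminus H)\,(2/3)^2\ge\tfrac29\beta,
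\]
which is false for small $\delta$.\qed

\subsection{Proof of Proposition \ref{negative}}

The construction is in the spirit of \cite{Osin,Yao,GLY}. Let $\Gamma=\SA(2,\Z)$, and define
\[
x_1(v)=\begin{pmatrix}1&1\\0&1\end{pmatrix}v+\begin{pmatrix}0\\1\end{pmatrix},\qquad
x_2(v)=\begin{pmatrix}1&0\\-1&1\end{pmatrix}v.
\]
The linear parts generate $\SL(2,\Z)$. The maps $x_1x_2x_1$ and $x_2x_1x_2$ differ by the primitive translation $(1,1)$. So $x_1$ and $x_2$ generate $\Gamma$.

The matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ has two fixed points on the real projective line, and each $\theta(x_i)$ maps this pair to a disjoint pair. Choose a neighbourhood $Z$ of the pair with $\theta(x_i)^{\pm1}Z\cap Z=\emptyset$. Choose a power $a$ of the matrix such that $a^j$ maps the complement of $Z$ into $Z$ for every $j\ne0$. By ping-pong, every product
\begin{equation}\label{eq:word}
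a^{j_0}z_1a^{j_1}\cdots z_ra^{j_r},\qquad z_i\in\{x_1^{\pm1},x_2^{\pm1}\},\quad j_0,\dots,j_r\ne0,
\end{equation}
has non-trivial linear part.

Given $M\ge1$, put $y_i=a^{(2i-1)M}x_ia^{-2iM}$ for $i=1,2$. Then $S=\{a,y_1,y_2\}$ generates $\Gamma$. Let $H$ be generated by the elements $a^{-j}y_ia^j$ with $0\le j<M$. The integers $lM-j$, for $1\le l\le4$ and $0\le j<M$, are positive and distinct. So every non-empty reduced word in the generators of $H$ has the form \eqref{eq:word}, with $j_r<0$. Consequently $H$ contains no non-zero translation, and no $a^j$ with $j>0$.

Thus $\Z^2$ acts freely on $\Gamma/H$, and $\ell^2(\Gamma/H)$ has no non-zero $\Z^2$-invariant vector. The cosets $a^jH$ with $0\le j<M$ are distinct, and they are fixed by $y_1$ and $y_2$. Their normalized indicator function is moved by $a$ by at most $\sqrt{2/M}$. Hence $\kappa_\Gamma(S,\ell^2(\Gamma/H))\le\sqrt{2/M}$.\qed

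\end{document}
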